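\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Ab}{\mathbf A}
\newcommand{\Bb}{\mathbf B}
\newcommand{\Eb}{\mathbf E}
\newcommand{\Fb}{\mathbf F}
\newcommand{\Gb}{\mathbf G}
\newcommand{\Kb}{\mathbf K}
\newcommand{\Pb}{\mathbf P}
\newcommand{\Rb}{\mathbf R}
\newcommand{\Sb}{\mathbf S}
\newcommand{\Tb}{\mathbf T}
\newcommand{\Yb}{\mathbf Y}
\newcommand{\Zb}{\mathbf Z}
\newcommand{\Rt}{\tilde{\mathbf R}}
\newcommand{\Pt}{\tilde{\mathbf P}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diam}{diam}

\newtheorem{thm}{Theorem}[section]
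\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Weyl asymptotics in non-divergence form]{Weyl asymptotics for elliptic operators in non-divergence form with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Weyl formula for the complex Dirichlet eigenvalues of a uniformly elliptic second order operator in non-divergence form with real bounded measurable coefficients, in an arbitrary bounded open subset of $\R^d$. The formula holds for every Green operator of the problem, although this operator is in general not unique.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The eigenvalue problem in non-divergence form}
Let $\Om\subset\R^d$, $d\ge2$, be a nonempty bounded open set. We consider the problem
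\begin{equation}\label{Problem}
\Lc u\equiv-\sum_{i,j}a_{ij}(x)\partial_i\partial_ju+b(x)\cdot\nabla u+c(x)u=\la u\ \text{ in }\Om,\qquad u=0\ \text{ on }\partial\Om,
\end{equation}
where the coefficients are real, bounded and measurable, and the symmetric matrix $a=(a_{ij})$ is uniformly positive definite. Such operators are associated with diffusion processes. They also arise in stochastic control and in the linearization of fully nonlinear equations, where boundedness and ellipticity are often all that is known about the coefficients. The operator $\Lc$ is not symmetric, and its eigenvalues are in general complex. The question is whether they obey the Weyl law.

For operators in \emph{divergence} form the corresponding question was settled more than fifty years ago. M.Sh.~Birman and M.Z.~Solomyak \cite{BS} proved the Weyl formula for self-adjoint Dirichlet problems with measurable coefficients in an arbitrary bounded open set; see \cite{Ro72} for unbounded sets. Their method is variational.

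The study of the non-self-adjoint problem \eqref{Problem} goes back to T.~Carleman \cite{Ca}, who treated smooth coefficients. The smoothness requirements were lowered by S.~Agmon \cite{Ag}, R.~Beals \cite{Be} and others. M.S.~Agranovich, R.~Denk and M.~Faierman \cite{ADF} reached \emph{continuous} leading coefficients and a boundary of class $C^{1,1}$. Continuity is also the hypothesis in the more recent work \cite{NN} on a related non-self-adjoint problem. This line of argument relies on estimates of the resolvent in Sobolev spaces, obtained by freezing the coefficients.

For measurable coefficients in non-divergence form there is no quadratic form, and the Sobolev estimates fail in general. Moreover, N.~Nadirashvili \cite{Na} discovered that for $d\ge3$ the Dirichlet problem itself may have several solutions, obtained from different smooth approximations of the same coefficients; see also \cite{Sa}. What remains available is the Aleksandrov--Bakelman--Pucci (ABP) estimate and the Krylov--Safonov theory \cite{KS}. They give bounds for the \emph{principal} eigenvalue which do not depend on the smoothness of the coefficients \cite{BNV,Cab}, and also bounds for the heat kernel \cite{Es}. To our knowledge, the asymptotics of the higher eigenvalues has remained unknown. For $d\ge3$ we are not even aware of a proof that there are infinitely many of them. Some caution is in order here, since non-self-adjoint elliptic operators, even smooth ones, may violate the Weyl formula \cite{AM}.

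In this paper we prove the Weyl formula for \eqref{Problem} with no regularity conditions on the coefficients or on the boundary. We use the idea by which G.~Rozenblum \cite{Ro} found the asymptotics of Poincar\'e--Steklov eigenvalues in Lipschitz domains. Bounded coefficients cannot be approximated by regular ones uniformly, but they can be in an integral norm. In \cite{Ro} the difference of the two resolvents is written as a product, in which the non-smooth operator enters only through an estimate depending on its ellipticity constant. The integral norm of the error in the coefficients then controls the spectral size of this product, and a perturbation lemma of Birman and Solomyak justifies the passage to the limit.

Two ingredients of this scheme have to be replaced. The first is the estimate of the non-smooth factor, which in \cite{Ro} comes from the energy inequality. We work in the Banach space $L_{2d}(\Om)$ and derive such an estimate from the ABP and weak Harnack inequalities (Proposition \ref{Prop.weight}). The second is the perturbation lemma, which concerns singular numbers and eigenvalues of self-adjoint operators. Its substitute, Lemma \ref{Lem.pert}, is proved by comparing perturbation determinants. This lemma has several predecessors. Determinants are a classical tool for comparing non-self-adjoint spectra, see \cite{MM,Sj}, and we use their Banach space version from \cite{DHHK}. Perturbations of the form `small norm plus small rank' are familiar in the theory of Toeplitz-like matrices \cite{Ti}, and non-Hermitian perturbations of Hermitian matrix sequences were studied in \cite{GS,BSC}.

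\subsection{Setting}
Fix $\nu\in(0,1]$ and $\beta\ge0$. We write $\Lc\in\Ec(\nu,\beta)$ if the coefficients in \eqref{Problem} are real and measurable in $\R^d$, the matrix $a$ is symmetric, and
\begin{equation}\label{class}
\nu|\xi|^2\le a(x)\xi\cdot\xi\le\nu^{-1}|\xi|^2,\qquad |b(x)|\le\beta,\qquad 0\le c(x)\le\beta^2 .
\end{equation}
The sign condition on $c$ only fixes the origin of the spectral parameter. Throughout the paper
\[
p=2d ,
\]
functions on $\Om$ are extended by zero, and $\|\cdot\|$ without a subscript denotes the operator norm. The underlying space is the complex space $L_p(\Om)$, unless another one is specified.

Following the usual practice for this class of equations (`good solutions', see \cite{CEF,Sa}), we define solutions by approximation. A \emph{regularization} of the problem is a sequence $(\Lc_k,\Om_k)$ with the following properties:
\begin{itemize}
\item the operators $\Lc_k\in\Ec(\nu,\beta)$ have smooth coefficients, which converge to those of $\Lc$ almost everywhere in $\Om$;
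\item the open sets $\Om_k\subset\Om$ have smooth boundaries, and every compact subset of $\Om$ lies in $\Om_k$ for all large $k$.
\end{itemize}
Regularizations exist: one mollifies the coefficients and exhausts the set. For $f\in L_p(\Om)$, let $\Gb_kf\in W^2_p(\Om_k)$ be the solution of $\Lc_ku=f$ in $\Om_k$, $u|_{\partial\Om_k}=0$ (see \cite[Theorem 9.15]{GT}), extended by zero.

\begin{defin}
An operator $\Gb$ in $L_p(\Om)$ is a \emph{Green operator} of $\Lc$ if it is the strong limit of $\Gb_k$ for some regularization.
\end{defin}

We show in Section \ref{Sect.Green} that Green operators exist and are compact. Whenever the Dirichlet problem is solvable in $W^2_p(\Om)\cap C(\overline\Om)$ for all $f\in L_p(\Om)$, the Green operator is unique and is the usual inverse of $\Lc$. In general it is not unique, by \cite{Na}.

The \emph{characteristic numbers} of a compact operator are the reciprocals of its nonzero eigenvalues, repeated according to algebraic multiplicity. The \emph{eigenvalues} $\la_j$ of the problem \eqref{Problem} are the characteristic numbers of $\Gb$, ordered by non-decreasing modulus. For $r>0$ and $0<\vartheta\le\pi$ we set
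\[
N(r)=\#\{j:|\la_j|\le r\},\qquad N(r,\vartheta)=\#\{j:|\la_j|\le r,\ |\arg\la_j|\ge\vartheta\},
\]
where $\arg\la\in(-\pi,\pi]$.

\subsection{The asymptotic formula. Main results}
Let $\omega_d$ be the volume of the unit ball in $\R^d$. The Weyl coefficient is
\begin{equation}\label{coeff}
W(a)=(2\pi)^{-d}\,|\{(x,\xi)\in\Om\times\R^d:a(x)\xi\cdot\xi<1\}|=\frac{\omega_d}{(2\pi)^d}\int_\Om\frac{dx}{\sqrt{\det a(x)}},
\end{equation}
and the relations in question are
\begin{equation}\label{formula}
\lim_{r\to\infty}r^{-d/2}N(r)=W(a),\qquad \lim_{r\to\infty}r^{-d/2}N(r,\vartheta)=0\quad\text{for every }\vartheta\in(0,\pi].
\end{equation}
For comparison, we state what the results of \cite{Ag,ADF} give for our problem. This theorem is not used below.

\begin{thm}\label{Th.old}
If $\partial\Om$ is of class $C^{1,1}$ and $a$ is continuous in $\overline\Om$, then \eqref{formula} holds.
\end{thm}

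Our main result removes both hypotheses.

\begin{thm}\label{Th.main}
Let $\Om\subset\R^d$ be a bounded open set and let $\Lc\in\Ec(\nu,\beta)$. Then \eqref{formula} holds for every Green operator of $\Lc$. In particular, there are infinitely many eigenvalues, and $|\la_j|\sim(j/W(a))^{2/d}$ as $j\to\infty$.
\end{thm}

Thus the non-uniqueness in the Dirichlet problem does not affect the leading term of the spectral asymptotics. We will in fact prove a more general statement, which carries information for smooth coefficients as well.

\begin{thm}\label{Th.general}
Let $\Fc\subset\Ec(\nu,\beta)$ be a family of operators whose matrices $a$ form a relatively compact set in $L_1(\Om)$. Then, for each $\vartheta$, the limits in \eqref{formula} are uniform with respect to $\Lc\in\Fc$ and to the choice of the Green operator.
\end{thm}

The asymptotics is accompanied by an estimate of the correct order, uniform over the whole class.

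\begin{thm}\label{Th.estimate}
For every Green operator of any $\Lc\in\Ec(\nu,\beta)$,
\begin{equation}\label{Est}
N(r)\le C(d,\nu)\,|\Om|\,r^{d/2}\qquad\text{for all }r>0\text{ with }r\ge\beta^2.
\end{equation}
In particular, if $b=0$ and $c=0$, then $|\la_j|\ge C(d,\nu)^{-2/d}(j/|\Om|)^{2/d}$ for all $j$.
\end{thm}

\begin{rem}
In the situation of Theorem \ref{Th.old} only finitely many eigenvalues lie outside any given sector around the positive half-axis. This is no longer true in the generality of Theorem \ref{Th.main}; see the Appendix.
\end{rem}

The proof is organized as follows. Instead of $\Gb$ we study the resolvent $\Rb_h=(1+h^2\Lc)^{-1}$ with $h=r^{-1/2}$, constructed in Section \ref{Sect.Green}. In Section \ref{Sect.Est} we show that, for a bounded function $V$, the product $\Rb_hV$ is close in norm to an operator of rank $O(h^{-d}\|V\|_{L_1})$. Section \ref{Sect.Lemma} contains the perturbation lemma. In Section \ref{Sect.Appr} we introduce the resolvent $\Rt_h$ of an operator with piecewise constant coefficients, whose spectrum is explicit. In Section \ref{Sect.Pert} we factorize $\Rb_h-\Rt_h$ so that all derivatives fall on $\Rt_h$. Section \ref{Sect.Concl} completes the argument.

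\section{The Green operator}\label{Sect.Green}

\subsection{A priori estimates}
We use three classical facts about real strong solutions. Their constants do not depend on the regularity of the coefficients.

\smallskip
\noindent\emph{The ABP estimate} \cite[Theorem 9.1]{GT}. Let $D$ be a bounded open set, $\Lc\in\Ec(\nu,\beta)$ and $\tau\ge0$. If $u\in C(\overline D)\cap W^2_{d,\mathrm{loc}}(D)$ and $(\Lc+\tau)u\le f$ in $D$, then
\begin{equation}\label{ABP}
\sup_Du\le\sup_{\partial D}u_++C(d,\nu,\beta,\diam D)\|f\|_{L_d(D)}.
\end{equation}
For $f=0$ this is the maximum principle.

\smallskip
\noindent\emph{The interior H\"older estimate} \cite[Corollary 9.24]{GT}. Functions $u\in W^2_d(D)$ for which $\|u\|_{L_\infty(D)}$ and $\|\Lc u\|_{L_d(D)}$ are bounded by a fixed constant are equicontinuous on compact subsets of $D$, uniformly in $\Lc\in\Ec(\nu,\beta)$.

\smallskip
\noindent\emph{The weak Harnack inequality} \cite[Theorem 9.22]{GT}. Let $\Lc\in\Ec(\nu,1)$ have $c=0$, and let $0<t\le1$. If $v\in W^2_{d,\mathrm{loc}}(\R^d)$ satisfies $v\ge0$ and $\Lc v\ge-f$ in the ball $B(x,2t)$, then
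\begin{equation}\label{WH}
\Big(\frac1{|B(x,t)|}\int_{B(x,t)}v^\sigma dy\Big)^{1/\sigma}\le C\Big(\inf_{B(x,t)}v+t\|f\|_{L_d(B(x,2t))}\Big),
\end{equation}
where $\sigma\in(0,1]$ and $C$ depend only on $d$ and $\nu$.

\subsection{Existence. The resolvent}
For $h>0$, let $\Rb_{h,k}f$ be the solution of $(1+h^2\Lc_k)u=f$ in $\Om_k$, $u|_{\partial\Om_k}=0$, extended by zero. By the maximum principle, $\Rb_{h,k}$ preserves positivity.

\begin{lem}\label{Lem.Green}
Every regularization contains a subsequence along which $\Gb_k$ converges strongly. Every Green operator $\Gb=\lim\Gb_k$ is compact and has the following properties.
\begin{enumerate}
\item For each $h>0$ the operator $h^2+\Gb$ is invertible, and $\Rb_h:=\Gb(h^2+\Gb)^{-1}$ is the strong limit of $\Rb_{h,k}$.
\item The characteristic numbers of $\Rb_h$ are $1+h^2\la_j$.
\item If $u\in W^2_p(\Om)\cap C(\overline\Om)$ and $u|_{\partial\Om}=0$, then $\Gb\Lc u=u$ and $\Rb_h(1+h^2\Lc)u=u$.
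\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{ABP}, the functions $\Gb_kf$ with $\|f\|_{L_p}\le1$ are uniformly bounded. On a compact subset of $\Om$ they are equicontinuous for large $k$, and each individual $\Gb_k$ is compact. Hence the set of all these functions is relatively compact in $L_p(\Om)$. A diagonal procedure over a countable dense set of $f$ gives a strongly convergent subsequence. The same compactness shows that any strong limit is a compact operator.

(1) The functions $u_k=\Rb_{h,k}f$ are uniformly bounded by \eqref{ABP}, and $h^2u_k=\Gb_k(f-u_k)$. So they form a relatively compact set in $L_p(\Om)$, and each limit point $u$ satisfies $h^2u=\Gb(f-u)$, that is,
\[
(h^2+\Gb)(f-u)=h^2f .
\]
Thus $h^2+\Gb$ is surjective, and by the Fredholm alternative it is invertible. The last equation now gives $u=\Rb_hf$ for every limit point.

(2) We have $1-(1+h^2\la)\Rb_h=h^2(1-\la\Gb)(h^2+\Gb)^{-1}$. The last factor is invertible and commutes with $\Gb$, so the corresponding root subspaces coincide.

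(3) The function $v_k=u-\Gb_k\Lc u$ satisfies $\Lc_kv_k=(\Lc_k-\Lc)u$ in $\Om_k$. The right-hand side tends to zero in $L_d(\Om)$ by dominated convergence. On $\overline\Om\setminus\Om_k$ we have $v_k=u$, and the supremum of $|u|$ over this set tends to zero. By \eqref{ABP}, $v_k\to0$ uniformly, so $\Gb\Lc u=u$. Then $\Gb(1+h^2\Lc)u=(h^2+\Gb)u$, which is the second identity.
\end{proof}

\section{Spectral estimates for the resolvent}\label{Sect.Est}

For a bounded operator $\Kb$ in a Banach space and $\e>0$, set
\[
n(\e,\Kb)=\inf\{\rank\Fb:\ \|\Kb-\Fb\|\le\e\}.
\]
For a compact operator in a Hilbert space this is the counting function of singular numbers. It follows from the definition that
\begin{equation}\label{KyFan}
\begin{gathered}
n(\e_1+\e_2,\Kb_1+\Kb_2)\le n(\e_1,\Kb_1)+n(\e_2,\Kb_2),\\
n(M\e,\Kb\Yb)\le n(\e,\Kb)\quad\text{if }\|\Yb\|\le M.
\end{gathered}
\end{equation}

In this section $h>0$ satisfies $h\beta\le1$, and the constants $C$, $\kappa$ depend only on $d$ and $\nu$. For $m\in\Z^d$ we write
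\[
Q_m=h\big(m+[0,1)^d\big),\qquad [f]_{q,m}=\Big(h^{-d}\int_{Q_m}|f|^qdx\Big)^{1/q}.
\]
Then $[f]_{d,m}\le[f]_{p,m}$ and $\|f\|^p_{L_p}=h^d\sum_m[f]^p_{p,m}$.

In the next two proofs we make the same reductions. By Lemma \ref{Lem.Green}(1) it suffices to prove the estimates for $\Rb_{h,k}$. The dilation $x\mapsto x/h$ turns $1+h^2\Lc_k$ into $1+\Lc$ with some $\Lc\in\Ec(\nu,1)$, so we may take $h=1$. Splitting $f$ into four nonnegative parts, we may take $f\ge0$. We are thus dealing with a function $u\ge0$ such that
\begin{equation}\label{reduced}
(1+\Lc)u=f\ \text{ in }D,\qquad u\in W^2_p(D)\cap C(\R^d),\qquad u=0\ \text{ outside }D,
\end{equation}
where $D$ is a bounded open set with smooth boundary.

\subsection{Localization}

\begin{lem}\label{Lem.local}
There are $C,\kappa>0$ such that for all $f\in L_p(\Om)$ and $m\in\Z^d$,
\begin{equation}\label{local}
\|\Rb_hf\|_{L_\infty(Q_m)}\le C\sum_{m'}e^{-\kappa|m-m'|}[f]_{d,m'}.
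\end{equation}
In particular, $\|\Rb_h\|\le C$.
\end{lem}

\begin{proof}
Consider \eqref{reduced}. By linearity and translation we may assume that $f$ vanishes outside $Q_0$. Let $M=\max u$ and $g(x)=\exp(-\kappa\sqrt{1+|x|^2})$. For $\kappa\le1$ the first and second derivatives of $g$ are bounded by $C\kappa g$. Hence $(1+\Lc)g\ge0$ once $\kappa$ is small enough. The maximum principle in $D\setminus\overline{Q_0}$ gives $u\le Mg/\min_{\overline{Q_0}}g$, and therefore
\begin{equation}\label{decay}
u(x)\le C_1Me^{-\kappa|x|},\qquad x\in\R^d .
\end{equation}
Choose $\varrho=\varrho(d,\nu)$ so that $C_1e^{-\kappa\varrho}\le1/2$. Then $u\le M/2$ for $|x|\ge\varrho$, and \eqref{ABP} in $D\cap B(0,\varrho)$ yields $M\le M/2+C\|f\|_{L_d(Q_0)}$. Substituting the resulting bound for $M$ into \eqref{decay}, we get \eqref{local}. The bound for the norm follows by Young's inequality for convolutions on $\Z^d$.
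\end{proof}

\subsection{Approximation by step functions}
For a positive integer $l$, divide each $Q_m$ into $l^d$ equal cubes. Let $\Pb_l$ be the operator which replaces a function by its mean value on each of these small cubes.

Since $\partial\Om$ is arbitrary, $\Rb_hf$ need not be continuous up to the boundary. It is nevertheless well approximated by step functions in the integral sense.

\begin{lem}\label{Lem.step}
For every $\eta>0$ there is $l=l(d,\nu,\eta)$ such that
\[
\|(1-\Pb_l)\Rb_hf\|_{L_p(\R^d)}\le\eta\|f\|_{L_p(\Om)},\qquad f\in L_p(\Om).
\]
\end{lem}

\begin{proof}
Let $u$ be as in \eqref{reduced}, let $J$ be a positive integer, and let $l\ge4^J\sqrt d$. We will prove that
\begin{equation}\label{step}
[u-\Pb_lu]_{p,m}\le CJ^{-\sigma/p}\sum_{m'}e^{-\kappa|m-m'|}[f]_{p,m'},
\end{equation}
with $\sigma$ from \eqref{WH}. The lemma then follows by Young's inequality, if $J$ is large.

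We may assume that $m=0$ and that the sum in \eqref{step} equals $1$. In the ball $B(0,\sqrt d+2)$ we then have $0\le u\le C$, by Lemma \ref{Lem.local}, and the $L_d$ norm of $f$ over this ball is at most $C$. For $x\in B':=B(0,\sqrt d+1)$ and $0<t\le1$, put $M(x,t)=\sup_{B(x,t)}u$.

First we apply the weak Harnack inequality across $\partial D$. Let $\Lc_0=\Lc-c$, so that $\Lc_0u\le f$ in $D$. Take a smooth convex function $\Phi$ on $\R$ which vanishes in a neighborhood of $(-\infty,0]$ and satisfies $0\le\Phi'\le1$. Then $\Phi(u)$ has compact support in $D$ and belongs to $W^2_p(\R^d)$. Also $\Phi(u)\le u$, and
\[
\Lc_0\Phi(u)=\Phi'(u)\Lc_0u-\Phi''(u)\,a\nabla u\cdot\nabla u\le f\quad\text{a.e. in }\R^d.
\]
For $t\le1/2$, apply \eqref{WH} to $v=M(x,2t)-\Phi(u)$, and let $\Phi(s)$ tend to $s_+$ uniformly. Since $0\le v\le C$ in $B(x,2t)$, we have $v\le Cv^\sigma$ there, and we obtain
\begin{equation}\label{step1}
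\frac1{|B(x,t)|}\int_{B(x,t)}\big(M(x,2t)-u(y)\big)dy\le C\big(M(x,2t)-M(x,t)+t\big)^\sigma .
\end{equation}

Next we choose the scale. The sum of the nonnegative differences $M(x,2t)-M(x,t)$ over $t=2^{-i}$, $J\le i<2J$, telescopes and does not exceed $C$. So for one of these values of $t$,
\[
\int_{B'}\big(M(x,2t)-M(x,t)\big)dx\le C/J .
\]
Fix this $t$ and note that $t\le1/J$. For $y\in Q_0$ define
\[
g(y)=\frac1{|B(y,t)|}\int_{B(y,t)}\big(M(x,2t)-u(y)\big)dx\ge0 .
\]
Integrating \eqref{step1} over $x\in B'$ and using the Fubini theorem and H\"older's inequality, we get $\int_{Q_0}g\,dy\le CJ^{-\sigma}$.

Finally, let $y,y'\in Q_0$ lie in the same small cube. Then $|y-y'|\le4^{-J}\le t/2$, so $B(y,t/2)\subset B(y,t)\cap B(y',t)$. For $x\in B(y,t/2)$,
\[
|u(y)-u(y')|\le\big(M(x,2t)-u(y)\big)+\big(M(x,2t)-u(y')\big).
\]
Averaging in $x$ gives $|u(y)-u(y')|\le2^d(g(y)+g(y'))$. Hence $|u-\Pb_lu|\le2^d(g+\Pb_lg)$ on $Q_0$, and $\|u-\Pb_lu\|_{L_1(Q_0)}\le CJ^{-\sigma}$. Since $|u-\Pb_lu|\le C$ on $Q_0$, this implies \eqref{step}.
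\end{proof}

\subsection{An estimate involving the integral norm of a weight}
The following statement is the only estimate for the non-smooth operator that we need, apart from $\|\Rb_h\|\le C$.

\begin{proposition}\label{Prop.weight}
For every $\e>0$ there is $C_\e=C(d,\nu,\e)$ such that, for any measurable function $V$ on $\Om$ with $|V|\le1$,
\begin{equation}\label{weight}
n(\e,\Rb_hV)\le C_\e h^{-d}\|V\|_{L_1(\Om)} .
\end{equation}
In particular, $n(\e,\Rb_h)\le C_\e h^{-d}|\Om|$.
\end{proposition}

\begin{proof}
Fix $\eta>0$ and let $I=\{m\in\Z^d:[V]_{p,m}>\eta\}$. Since $|V|^p\le|V|$,
\[
\#I\le\eta^{-p}h^{-d}\|V\|_{L_1}.
\]
Write $V=V_1+V_2$, where $V_2=V$ on $\bigcup_{m\in I}Q_m$ and $V_2=0$ elsewhere. As $p=2d$, H\"older's inequality gives
\[
[V_1f]_{d,m}\le[V_1]_{p,m}[f]_{p,m}\le\eta[f]_{p,m}
\]
for all $m$. By \eqref{local} and Young's inequality, $\|\Rb_hV_1\|\le C\eta$.

Choose an integer $T$ such that $\sum_{|m|>T}e^{-\kappa|m|}\le\eta$. Let $E$ be the part of $\Om$ covered by the cubes $Q_m$ with $\operatorname{dist}(m,I)\le T$. Again by \eqref{local},
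\[
\|(1-\one_E)\Rb_hV_2\|\le C\eta .
\]
With $l$ from Lemma \ref{Lem.step}, we also have $\|\one_E(1-\Pb_l)\Rb_hV_2\|\le\eta$. Thus $\Rb_hV$ differs by at most $C\eta$ in norm from the operator $\one_E\Pb_l\Rb_hV_2$, whose rank is at most $l^d(2T+1)^d\,\#I$. It remains to take $\eta=\e/C$.
\end{proof}

\section{An asymptotic perturbation lemma}\label{Sect.Lemma}

\subsection{Perturbation determinants}
For a finite rank operator $\Fb$ in a complex Banach space, $\det(1+\Fb)$ is the product of the numbers $1+z$ over the nonzero eigenvalues $z$ of $\Fb$, with algebraic multiplicities. This determinant is multiplicative, and
\begin{equation}\label{detbound}
\log|\det(1+\Fb)|\le\rank\Fb\cdot\log(1+\|\Fb\|).
\end{equation}
We use the following fact; see \cite[Sect.~2.2]{DHHK}. Let a compact operator be split as $\Kb=\Sb+\Tb$, with $\Tb$ of finite rank. Then the function
\begin{equation}\label{det}
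D(w)=\det\big(1-w(1-w\Sb)^{-1}\Tb\big)=\det\big((1-w\Sb)^{-1}(1-w\Kb)\big)
\end{equation}
is holomorphic in the disk $|w|\,\|\Sb\|<1$, and $D(0)=1$. Its zeros, counted with multiplicities, are exactly the characteristic numbers of $\Kb$ in this disk.

This already gives the eigenvalue estimate.

\begin{proof}[Proof of Theorem \ref{Th.estimate}]
Let $h=r^{-1/2}$, so that $h\beta\le1$. By Proposition \ref{Prop.weight}, $\Rb_h=\Sb+\Tb$ with $\|\Sb\|\le1/8$ and $\rank\Tb\le C|\Om|h^{-d}$. By Lemma \ref{Lem.local}, $\|\Tb\|\le C$. So the function \eqref{det} satisfies $\log|D(w)|\le C|\Om|h^{-d}$ for $|w|\le4$. By Jensen's formula it has at most $C|\Om|h^{-d}$ zeros with $|w|\le2$. These include all the numbers $1+h^2\la_j$ with $|\la_j|\le r$.
\end{proof}

\subsection{Comparison of spectra}
We denote by $w_j(\Kb)$ the characteristic numbers of a compact operator $\Kb$.

\begin{lem}\label{Lem.pert}
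Let $\Ab_s,\Bb_s$, $s=1,2,\dots$, be compact operators in a complex Banach space, and let $N_s>0$. Suppose that
\begin{enumerate}
\item $\|\Ab_s\|,\|\Bb_s\|\le M$ for some $M>0$;
\item $1-w\Bb_s$ is invertible for $w\in\C\setminus[1,\infty)$, and the inverse is bounded uniformly in $s$ and locally uniformly in $w$;
\item for every $\e>0$, $n(\e,\Bb_s)=O(N_s)$ and $n(\e,\Ab_s-\Bb_s)=o(N_s)$ as $s\to\infty$.
\end{enumerate}
Then, for every continuous function $\varphi$ on $\C$ with compact support,
\begin{equation}\label{pert}
\sum_j\varphi(w_j(\Ab_s))-\sum_j\varphi(w_j(\Bb_s))=o(N_s).
\end{equation}
\end{lem}

\begin{proof}
Choose $\delta>0$ so that the disk $U=\{|w|<1/(3\delta)\}$ contains the support of $\varphi$. The slit disk $U_0=U\setminus[1,\infty)$ is connected and contains $0$. We omit the index $s$ from the operators. By (3) and a diagonal choice of $\e=\e_s\to0$, we can write
\begin{gather*}
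\Bb=\Sb+\Tb,\qquad\|\Sb\|\le\delta,\qquad\rank\Tb=O(N_s),\\
\Ab=\Bb+\Eb+\Fb,\qquad\|\Eb\|\to0,\qquad\rank\Fb=o(N_s).
\end{gather*}
By (1), the norms of $\Tb$ and $\Fb$ are bounded. Put $\Sb'=\Sb+\Eb$ and $\Bb'=\Bb+\Eb$. For large $s$ we have $\|\Sb'\|\le2\delta$, so the inverses of $1-w\Sb$ and $1-w\Sb'$ have norms at most $3$ in $U$. Define, for $w\in U$,
\begin{gather*}
D_B=\det\big(1-w(1-w\Sb)^{-1}\Tb\big),\qquad D_{B'}=\det\big(1-w(1-w\Sb')^{-1}\Tb\big),\\
D_A=\det\big(1-w(1-w\Sb')^{-1}(\Tb+\Fb)\big).
\end{gather*}

\emph{A one-sided comparison.} Let $w$ range over a compact subset of $U_0$. By (2), for large $s$ both $1-w\Bb$ and $1-w\Bb'$ have uniformly bounded inverses. The multiplicativity of the determinant, together with the resolvent identity for $\Sb$ and $\Sb'$, gives
\begin{align*}
D_A&=D_{B'}\det\big(1-w(1-w\Bb')^{-1}\Fb\big),\\
D_{B'}&=D_B\det\big(1-w^2(1-w\Bb)^{-1}\Eb(1-w\Sb')^{-1}\Tb\big).
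\end{align*}
In the first line the last determinant involves an operator of bounded norm and of rank $o(N_s)$. In the second line it involves an operator of norm $o(1)$ and of rank $O(N_s)$. By \eqref{detbound},
\begin{equation}\label{oneside}
\log|D_A(w)|\le\log|D_B(w)|+o(N_s)\quad\text{locally uniformly in }U_0 .
\end{equation}

\emph{Passage to the limit.} The functions $N_s^{-1}\log|D_A|$ and $N_s^{-1}\log|D_B|$ are subharmonic in $U$ and vanish at $0$. By \eqref{detbound} they are uniformly bounded from above. By the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{Ho}, any subsequence has a further subsequence along which they converge in $L_{1,\mathrm{loc}}(U)$ to subharmonic functions $v_A$ and $v_B$.

Neither $D_A$ nor $D_B$ has zeros with $|w|<1/M$. So the functions in both sequences are harmonic in a fixed neighborhood of $0$, and the mean value property gives $v_A(0)=v_B(0)=0$. Further, $D_B$ has no zeros in $U_0$, so $v_B$ is harmonic there. Thus $v_A-v_B$ is subharmonic in $U_0$. By \eqref{oneside} it is nonpositive almost everywhere in $U_0$, hence everywhere in $U_0$, and it vanishes at $0$. By the maximum principle, $v_A=v_B$ in $U_0$, and so almost everywhere in $U$.

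In the sense of distributions in $U$,
\[
\Delta\big(N_s^{-1}\log|D_A|\big)=2\pi N_s^{-1}\sum_j\delta_{w_j(\Ab_s)},
\]
and similarly for $D_B$. Along our subsequence these two sequences of positive measures have the same distributional limit $\Delta v_A=\Delta v_B$. For positive measures, distributional convergence implies convergence on continuous functions with compact support. This proves \eqref{pert} along the subsequence. Since the initial subsequence was arbitrary, \eqref{pert} holds.
\end{proof}

\section{The approximating operator}\label{Sect.Appr}

\subsection{Piecewise constant coefficients}
From now on $h$ is small: $h\le4^{-4}$ and $h\beta\le1$. Consider the lattice of cubes with side $\ell=h^{1/2}$. Let $\mathcal K_h$ be the family of those open cubes of this lattice whose closures lie in $\Om$, and let $\Om_h$ be their union. For $K\in\mathcal K_h$, denote by $a_K$ the mean value of $a$ over $K$, and set $\tilde a=a_K$ on $K$. The matrices $a_K$ satisfy the bounds in \eqref{class}. We measure the quality of the approximation by
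\begin{equation}\label{gamma}
\gamma(h,a)=\|a-\tilde a\|_{L_1(\Om_h)}+|\Om\setminus\Om_h|+h^{1/4}|\Om| .
\end{equation}

As $h\to0$, the operators of averaging over the lattice cubes converge strongly to the identity in $L_1(\R^d)$, and they are contractions. Also, each point of $\Om$ lies in the closure of some $K\in\mathcal K_h$ for all small $h$. Consequently,
\begin{equation}\label{gamma0}
\gamma(h,a)\to0\quad\text{as }h\to0,\text{ uniformly on relatively compact sets of }a\text{ in }L_1(\Om).
\end{equation}

We define the operator $\Rt_h$ in $L_p(\Om)$ as follows. On each $K\in\mathcal K_h$, the function $w=\Rt_hf$ is the solution of
\begin{equation}\label{model}
w-h^2\sum_{i,j}\tilde a_{ij}\partial_i\partial_jw=f
\end{equation}
with \emph{periodic} boundary conditions. Outside $\Om_h$ we put $w=0$. Derivatives of $w$ are always taken inside the cubes $K$.

We also fix a cut-off function $\chi\in C_0^\infty(\Om_h)$ with $0\le\chi\le1$. We require that $\chi=1$ at all points of each $K\in\mathcal K_h$ whose distance from $\partial K$ is at least $h^{3/4}$, and that
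\begin{equation}\label{chi}
|\nabla\chi|\le Ch^{-3/4},\qquad|\nabla^2\chi|\le Ch^{-3/2}.
\end{equation}
The excluded layer occupies a fraction at most $2dh^{1/4}$ of each cube. Hence $\|1-\chi\|_{L_1(\Om)}\le C\gamma(h,a)$.

\subsection{Estimates and the spectrum}
It is essential that the constants in the next lemma depend on $\tilde a$ only through the ellipticity constant.

\begin{lem}\label{Lem.model}
The operator $\Rt_h$ is compact and has the following properties.
\begin{enumerate}
\item $\|h^{|\alpha|}\partial^\alpha\Rt_h\|\le C(d,\nu)$ for $|\alpha|\le2$.
\item For $z\in\C\setminus[1,\infty)$ the operator $1-z\Rt_h$ is invertible. The norm of the inverse is bounded locally uniformly in $z$, with a bound depending otherwise only on $d$ and $\nu$.
\item For every $\e>0$, with $C_\e=C(d,\nu,\e)$,
\[
n(\e,\Rt_h)\le C_\e h^{-d}|\Om|,\qquad n(\e,(1-\chi)\Rt_h)\le C_\e h^{-d}h^{1/4}|\Om| .
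\]
\item The characteristic numbers of $\Rt_h$ lie in $[1,\infty)$. For each $t>0$,
\[
h^d\,\#\{j:w_j(\Rt_h)\le1+t\}-W(a)t^{d/2}\to0\quad\text{as }h\to0,
\]
uniformly on relatively compact sets of $a$ in $L_1(\Om)$.
\end{enumerate}
\end{lem}

\begin{proof}
Identify $K$ with the torus $\R^d/\ell\Z^d$. There $\Rt_h$ is the Fourier multiplier $(1+q(h\xi))^{-1}$, where $q(\xi)=a_K\xi\cdot\xi$ and $\xi\in2\pi\ell^{-1}\Z^d$.

Let $\zeta$ range over a compact subset of $\C\setminus(-\infty,0]$. Then $|\zeta+q(\xi)|\ge C^{-1}(1+|\xi|^2)$. So the smooth functions
\[
\xi\mapsto(h\xi)^\alpha\big(\zeta+q(h\xi)\big)^{-1},\qquad|\alpha|\le2,
\]
satisfy the conditions of Mikhlin's theorem uniformly in $\zeta$, $h$ and $a_K$. They are therefore uniformly bounded multipliers in $L_p(\R^d)$. By de Leeuw's transference theorem \cite[Ch.~VII, Theorem 3.8]{SW}, their restrictions to the lattice are multipliers in $L_p$ on the torus, with no larger norms. Taking $\zeta=1$, we get (1) and the compactness. Taking $\zeta=1-z$, we get (2), because
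\[
\Big(1-\frac z{1+q}\Big)^{-1}=1+\frac z{1-z+q}.
\]

To prove (3), fix $\eta\in(0,1)$ and divide each $K$ into equal cubes with side between $\eta h/2$ and $\eta h$. Let $\Pt$ be the operator of averaging over these cubes, with $\Pt f=0$ outside $\Om_h$. By the Poincar\'e inequality and (1), $\|(1-\Pt)\Rt_h\|\le C\eta$. The rank of $\Pt$ is at most $|\Om|(\eta h/2)^{-d}$. The small cubes on which $\chi\not\equiv1$ have total volume at most $Ch^{1/4}|\Om|$, so the rank of $(1-\chi)\Pt$ is at most $Ch^{1/4}|\Om|(\eta h/2)^{-d}$. Choosing $\eta$ so that $C\eta\le\e$, we obtain (3).

Finally, the characteristic numbers of $\Rt_h$ are $1+(2\pi h/\ell)^2a_Km\cdot m$, where $m\in\Z^d$ and $K\in\mathcal K_h$. Since $\ell/h\to\infty$, counting lattice points in an ellipsoid shows that a cube $K$ contributes
\[
(2\pi)^{-d}\omega_d\,t^{d/2}h^{-d}\,|K|\,(\det a_K)^{-1/2}(1+o(1))
\]
of them to the interval $[1,1+t]$, uniformly in $a_K$. The function $(\det a)^{-1/2}$ is bounded and Lipschitz on the set of matrices satisfying \eqref{class}. Hence $\sum_K|K|(\det a_K)^{-1/2}$ differs from $\int_\Om(\det a)^{-1/2}dx$ by at most $C\gamma(h,a)$, and (4) follows from \eqref{gamma0}.
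\end{proof}

\section{The difference of resolvents}\label{Sect.Pert}

We now establish the counterpart of the factorization used in \cite{Ro}. Nothing is known about the second derivatives of $\Rb_hf$, so the factors must be ordered in such a way that only $\Rt_h$ is differentiated.

\begin{lem}\label{Lem.factor}
Let $\Yb_{ij}=h^2\partial_i\partial_j\Rt_h$. Then
\begin{equation}\label{factor}
\Rb_h-\Rt_h=\sum_{i,j}\big[\Rb_h\,\chi\,(a_{ij}-\tilde a_{ij})\big]\Yb_{ij}+\Rb_h(1-\chi)-(1-\chi)\Rt_h-\Rb_h\Zb,
\end{equation}
where $\|\Zb\|\le C(d,\nu,\beta)h^{1/4}$.
\end{lem}

\begin{proof}
Let $w=\Rt_hf$. The function $\chi w$ belongs to $W^2_p(\Om)\cap C(\overline\Om)$ and has compact support in $\Om$. By the Leibniz rule and \eqref{model},
\begin{equation}\label{Leibniz}
(1+h^2\Lc)(\chi w)=\chi f-\sum_{i,j}\chi(a_{ij}-\tilde a_{ij})\Yb_{ij}f+\Zb f,
\end{equation}
where
\[
\Zb f=h^2\Big(-2a\nabla\chi\cdot\nabla w-w\sum_{i,j}a_{ij}\partial_i\partial_j\chi+b\cdot\nabla(\chi w)+c\chi w\Big).
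\]
The bound for $\Zb$ follows from \eqref{chi} and Lemma \ref{Lem.model}(1). Apply $\Rb_h$ to \eqref{Leibniz}. By Lemma \ref{Lem.Green}(3), the left-hand side becomes $\chi\Rt_hf$. Thus
\[
\Rb_h\chi-\chi\Rt_h=\sum_{i,j}\Rb_h\chi(a_{ij}-\tilde a_{ij})\Yb_{ij}-\Rb_h\Zb,
\]
which is \eqref{factor}.
\end{proof}

\begin{proposition}\label{Prop.diff}
For every $\e>0$ there are $C_\e=C(d,\nu,\e)$ and $h_0=h_0(d,\nu,\beta,\e)>0$ such that
\begin{equation}\label{diff}
n(\e,\Rb_h-\Rt_h)\le C_\e h^{-d}\gamma(h,a),\qquad 0<h\le h_0 .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{KyFan}, it suffices to prove such an estimate, for all $\e$, for each of the $d^2+3$ terms in \eqref{factor}.

The functions $V_{ij}=\frac\nu2\chi(a_{ij}-\tilde a_{ij})$ satisfy $|V_{ij}|\le1$ and $\|V_{ij}\|_{L_1}\le C\gamma(h,a)$, while $\|\Yb_{ij}\|\le C$. So for the terms of the sum the estimate follows from Proposition \ref{Prop.weight} and \eqref{KyFan}. For $\Rb_h(1-\chi)$ it follows from the same proposition with $V=1-\chi$. For $(1-\chi)\Rt_h$ it is contained in Lemma \ref{Lem.model}(3). Finally, $\|\Rb_h\Zb\|\le C(d,\nu,\beta)h^{1/4}$, so $n(\e,\Rb_h\Zb)=0$ for small $h$.
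\end{proof}

\section{Completion of the proof}\label{Sect.Concl}

Theorem \ref{Th.main} is the case of Theorem \ref{Th.general} in which $\Fc$ consists of one operator.

\begin{proof}[Proof of Theorem \ref{Th.general}]
Take any operators $\Lc^{(s)}\in\Fc$, with matrices $a^{(s)}$, any Green operators $\Gb^{(s)}$ for them, and any numbers $r_s\to\infty$. Denote the corresponding eigenvalues by $\la^{(s)}_j$ and their counting functions by $N^{(s)}$. The numbers $W(a^{(s)})$ are bounded. So, to prove uniform convergence, it is enough to consider the case where $W(a^{(s)})$ has a limit $W$, and to show that
\begin{equation}\label{goal}
r_s^{-d/2}N^{(s)}(r_s)\to W,\qquad r_s^{-d/2}N^{(s)}(r_s,\vartheta)\to0 .
\end{equation}

Put $h_s=r_s^{-1/2}$ and $N_s=h_s^{-d}$. Let $\Ab_s=\Rb_{h_s}$ and $\Bb_s=\Rt_{h_s}$ be the operators constructed from $\Gb^{(s)}$ and $a^{(s)}$. They satisfy the conditions of Lemma \ref{Lem.pert}. Indeed, condition (1) follows from Lemmas \ref{Lem.local} and \ref{Lem.model}(1), and condition (2) is Lemma \ref{Lem.model}(2). Condition (3) follows from Lemma \ref{Lem.model}(3), Proposition \ref{Prop.diff} and \eqref{gamma0}.

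Let $\mu$ be the measure on $\C$ which is supported on $[0,\infty)$ and satisfies $\mu([0,t])=Wt^{d/2}$. By Lemma \ref{Lem.model}(4), the measures $h_s^d\sum_j\delta_{w_j(\Bb_s)-1}$ converge to $\mu$ on continuous functions with compact support. By Lemma \ref{Lem.pert} and Lemma \ref{Lem.Green}(2), the same is true for the measures
\[
\mu_s=h_s^d\sum_j\delta_{w_j(\Ab_s)-1}=r_s^{-d/2}\sum_j\delta_{\la_j^{(s)}/r_s}.
\]
The unit circle has $\mu$-measure zero. Hence $\mu_s(\{|z|\le1\})\to W$, which is the first relation in \eqref{goal}. The compact set $\{0\}\cup\{0<|z|\le1,\ |\arg z|\ge\vartheta\}$ also has $\mu$-measure zero. So its $\mu_s$-measure tends to zero, which is the second relation.
\end{proof}

\appendix
\section{Eigenvalues away from the positive half-axis}

We show that in Theorem \ref{Th.main} the function $N(r,\vartheta)$ may be unbounded, even if $b=0$ and $c=0$. Let $d=2$ and use polar coordinates $(\rho,\phi)$ in the annulus $A=\{1<\rho<2\}$. For real $\tau$, $|\tau|<1$, the matrix $I+\tau(e_\rho\otimes e_\phi+e_\phi\otimes e_\rho)$ is positive definite, and the corresponding operator is
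\[
\Lc_\tau u=-\Delta u-2\tau\,\partial_\rho(\rho^{-1}\partial_\phi u).
\]
For $u=g(\rho)e^{i\phi}$ the eigenvalue problem takes the form
\[
-g''-\rho^{-1}g'+\rho^{-2}g-2i\tau(g/\rho)'=\la g,\qquad g(1)=g(2)=0 .
\]
For $\tau=0$ its lowest eigenvalue is real and simple, with a real eigenfunction $g_0$ normalized by $\int_1^2g_0^2\rho\,d\rho=1$. This eigenvalue extends analytically in $\tau$, and
\[
\la'(0)=-2i\int_1^2(g_0/\rho)'g_0\,\rho\,d\rho=2i\int_1^2g_0^2\,\rho^{-1}d\rho\neq0 .
\]
So $\la(\tau)$ is not real for small $\tau\ne0$. Fix such a $\tau$.

Let $\Om$ be a bounded union of translates of the annuli $2^{-k}A$, $k\ge1$, with disjoint closures. On each of them take the correspondingly dilated and translated coefficients of $\Lc_\tau$. The dilated eigenfunction on the $k$-th annulus, extended by zero, satisfies the conditions of Lemma \ref{Lem.Green}(3). Therefore all the numbers $4^k\la(\tau)$ are eigenvalues, and they lie on one non-real ray.

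\end{document}
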